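\documentclass[11pt]{amsart}

\usepackage{amsmath,amssymb,mathtools}
\usepackage[T1]{fontenc}
\usepackage[colorlinks=true]{hyperref}

\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\HH}{\mathcal H}
\newcommand{\Reg}{\mathcal R}
\newcommand{\Sing}{\mathcal S}
\newcommand{\Cone}{\mathcal C}
\newcommand{\supp}{\operatorname{supp}}
\newcommand{\dist}{\operatorname{dist}}
\newcommand{\eps}{\varepsilon}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{conjecture}{Conjecture}
\newtheorem*{theoremA}{Theorem A}
\numberwithin{equation}{section}
\allowdisplaybreaks

\begin{document}

\title[Smoothness and analyticity from the measure of small balls]{Smoothness and analyticity from the measure of small balls}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We show that a Radon measure whose $k$-dimensional density ratio has a locally uniform asymptotic expansion in even powers of the radius is supported on a $C^\infty$ submanifold, apart from a closed set of dimension at most $k-3$. Such an expansion is also necessary for smoothness, and the codimension is arbitrary. It follows that every locally uniformly distributed measure has this regularity. In higher codimension only $C^{1,\beta}$ regularity was known, even for locally uniform measures. We also prove that the support of a locally $n$-uniform measure in $\R^{n+1}$ is a real analytic variety, for every $n$. Its singular set is a minimal submanifold, near which the support is a union of exact light cones.
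\end{abstract}

\maketitle

\section{Introduction}\label{sec:intro}

This paper studies how much regularity of a set can be read from the measure of small balls centered on it. Throughout, $\mu$ is a nonzero Radon measure in $\R^{n+1}$, $\Sigma=\supp\mu$, and $w_k$ is the volume of the unit ball of $\R^k$. We say that $\mu$ is {\bf locally uniformly distributed} if there is a function $g$ with
\begin{equation}\label{e:lud}
\mu(B(x,r))=g(r)\quad\text{for all }x\in\Sigma\text{ and }0<r\le1,
\end{equation}
and {\bf locally $k$-uniform} if moreover $g(r)=w_kr^k$. When \eqref{e:lud} holds for all $r>0$ we replace ``locally'' by ``globally''.

The global notions are central to Preiss's rectifiability theorem \cite{Pre87}. Kowalski and Preiss \cite{KoP87} proved that the support of a globally $n$-uniform measure in $\R^{n+1}$ is a hyperplane or, if $n\ge3$, a congruent copy of $\Cone\times\R^{n-3}$, where
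\begin{equation}\label{e:cone}
\Cone=\{x\in\R^4:Q(x)=0\},\qquad Q(x)=x_4^2-x_1^2-x_2^2-x_3^2,
\end{equation}
is the light cone. Kirchheim and Preiss \cite{KiP02} proved that the support of any globally uniformly distributed measure is a real analytic variety, that is, a closed set given locally as the zero set of a real analytic function. Both proofs use arbitrarily large balls. The local counterparts are the following conjectures, in the form given to them by Engelstein and Guill\'en-Mola \cite{EG25}.

\begin{conjecture}[Kowalski and Preiss]\label{con:quadric}
If $\mu$ is locally $n$-uniform in $\R^{n+1}$, then every connected component of $\Sigma$ lies in a quadric.
\end{conjecture}

\begin{conjecture}\label{con:analytic}
If $\mu$ is locally uniformly distributed, then $\Sigma$ is a real analytic variety.
\end{conjecture}

As evidence, \cite[Theorem 1.1]{EG25} shows that if the support of a locally $k$-uniform measure is $C^2$ near a point where its mean curvature vector vanishes, then the component of that point is a $k$-plane. It is pointed out there that for $k<n$ the support is not known to be $C^2$, although a regularity theory like the one in codimension $1$ is expected.

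To describe what is known, let $\Reg$ be the set of points of $\Sigma$ at which all tangent measures are flat, and let $\Sing=\Sigma\setminus\Reg$. The next statement is due to Preiss, Tolsa and Toro \cite{PTT09}, after work of David, Kenig and Toro \cite{DKT01} in codimension $1$. The dimension bound is due to Nimer \cite{Nim17,Nim18}. See \cite{Tej25} for an anisotropic version.

\begin{theoremA}
Let $1\le k\le n$ and $\gamma>0$. Suppose that for each compact $K\subset\Sigma$,
$$
\left|\frac{\mu(B(x,tr))}{\mu(B(x,r))}-t^k\right|\le C_Kr^\gamma\quad\text{for }x\in K,\ \tfrac12\le t\le1,\ 0<r\le1.
$$
Then $\mu$ has a positive, locally H\"older density with respect to $\HH^k|_\Sigma$, and $\Reg$ is a $k$-dimensional $C^{1,\beta}$ submanifold for some $\beta>0$. The set $\Sing$ is closed, is empty if $k\le2$, and has Hausdorff dimension at most $k-3$ otherwise.
\end{theoremA}

For locally $n$-uniform measures in $\R^{n+1}$, the set $\Reg$ is $C^\infty$ by \cite[Theorem 1.10]{DKT01}. Codimension $1$ is special here. The smooth potentials $x\mapsto\int f(|x-y|^2)\,d\mu(y)$ are constant on $\Sigma$, and a single one with nonzero gradient determines a hypersurface. In higher codimension their gradients need not span the normal space.

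Our first result continues Theorem A to all orders, in every codimension. We say that $\mu$ has a {\bf $k$-density expansion of order $\alpha$} if there are functions $a_j:\Sigma\to\R$ such that, for each compact $K\subset\Sigma$,
\begin{equation}\label{e:exp}
\Bigg|\frac{\mu(B(x,r))}{w_kr^k}-\sum_{0\le j<\alpha/2}a_j(x)r^{2j}\Bigg|\le C_Kr^\alpha\quad\text{for }x\in K,\ 0<r\le1,
\end{equation}
with $|a_j|\le C_K$ and $a_0\ge1/C_K$ on $K$. No continuity of the $a_j$ is assumed. Below, $C^s$ denotes the H\"older class when $s\notin\Z$ and the Zygmund class when $s\in\Z$.

\begin{theorem}[Smoothness from density expansions]\label{t:smooth}
Let $1\le k\le n$ and $\alpha>2$. If $\mu$ has a $k$-density expansion of order $\alpha$, then the conclusions of Theorem A hold, $\Reg$ is a $C^{1+\alpha/2}$ submanifold, and the density $a_0$ is $C^{\alpha/2}$ on $\Reg$. In particular, if $\mu$ has expansions of all orders, then $\Reg$ and $a_0|_\Reg$ are $C^\infty$.
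\end{theorem}

Conversely, a smooth positive density on a smooth submanifold has expansions of all orders (see \eqref{e:morse}; the $r^2$ term for $\HH^k$ is computed in \cite{KoP87,KaP89}). Thus, away from $\Sing$, smoothness is characterized by the behavior of the functions $r\mapsto\mu(B(x,r))$. The example $\Cone\times\R^{k-3}$ shows that the exceptional set is needed.

\begin{theorem}[Regularity in every codimension]\label{t:lud}
Let $\mu$ be locally uniformly distributed in $\R^{n+1}$. Then $\mu=c\,\HH^k|_\Sigma$ for some $c>0$ and some integer $0\le k\le n+1$. Outside a closed set of Hausdorff dimension at most $k-3$, which is empty if $k\le2$, the support is a $k$-dimensional $C^\infty$ submanifold. If $\mu$ is globally uniformly distributed, this submanifold is real analytic.
\end{theorem}

This is the regularity theory expected in \cite{EG25}, and it shows that the $C^2$ hypothesis made there holds at every flat point. It also adds to what is known in the global case, where \cite{KiP02} gives an analytic manifold only outside a set of dimension at most $k-1$.

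In codimension $1$ we can treat the singular points too. Lewis \cite{Lew15} showed, in the setting of Theorem A with $k=n=3$, that $\Sigma$ is $C^{1,\beta}$ diffeomorphic to $\Cone$ near each singular point. For $k=n$ in general, Badger and Lewis \cite{BL15} bounded the upper Minkowski dimension of $\Sing$ by $n-3$.

\begin{theorem}[Analyticity]\label{t:analytic}
Let $\mu$ be locally $n$-uniform in $\R^{n+1}$. Then $\Sigma$ is a real analytic variety. More precisely:
\begin{enumerate}
\item $\Reg$ is a real analytic hypersurface.
\item $\Sing$ is empty or is a real analytic minimal submanifold of dimension $n-3$. Near each point of $\Sing$, a real analytic diffeomorphism of the ambient space takes $\Sigma$ to $\Cone\times\R^{n-3}$.
\item For each $p\in\Sing$, the affine normal space of $\Sing$ at $p$ contains a congruent copy $\Cone_p$ of the entire cone $\Cone$, with vertex $p$, such that $\Cone_p\subset\Sigma$. These cones cover a neighborhood of $\Sing$ in $\Sigma$.
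\end{enumerate}
\end{theorem}

This proves Conjecture \ref{con:analytic} for the measures appearing in Conjecture \ref{con:quadric}. For these measures it also gives unique continuation from an arbitrary analytic variety, where \cite{EG25} treats planes.

\begin{corollary}[Unique continuation]\label{c:ucp}
Let $\mu$ be locally $n$-uniform in $\R^{n+1}$, let $z_0\in\Sigma$, and let $V\subset\R^{n+1}$ be a real analytic variety. Suppose that for every $N$ we have $\dist(x,V)=O(|x-z_0|^N)$ as $x\to z_0$ in $\Sigma$. Then $V$ contains the connected component of $z_0$ in $\Sigma$.
\end{corollary}

Here $V$ may be a quadric, or the support of another locally $n$-uniform measure. We do not prove Conjecture \ref{con:quadric}. For general locally uniformly distributed measures we obtain the smoothness in Theorem \ref{t:lud}, but not the analyticity predicted by Conjecture \ref{con:analytic}.

The difficulty in Theorem \ref{t:smooth} is that, at a plane, the measure of balls does not change to first order under normal perturbations. We use the second variation instead. Testing \eqref{e:exp} with an oscillating function of the radius, and averaging over the center with a slowly varying weight, removes all terms that are linear in the perturbation. What remains controls all normal components at once (Lemma \ref{l:key}). The reduction to a Liouville theorem by blow-up follows Simon \cite{Sim97}, and the scale is selected with a version of Tao's frequency envelopes \cite{Tao01}. The main point of Theorem \ref{t:analytic} is that any deviation from a union of exact cones creates a nondegenerate critical point of a distance function, which the measure of balls would detect.

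\section{Proof of Theorem \ref{t:lud}: Regularity in every codimension}\label{s:lud}

We first deduce Theorem \ref{t:lud} from Theorem \ref{t:smooth}. Since $g$ does not depend on the center, it is enough to find one point near which $\Sigma$ is smooth.

Fix $f_0\in C^\infty([0,\infty))$ with $f_0'<0$ on $[0,1)$ and $f_0=0$ on $[1,\infty)$. By \eqref{e:lud}, for $0<r\le1$ the smooth function
\begin{equation}\label{e:potential}
u_r(x)=\int f_0\big(|x-y|^2/r^2\big)\,d\mu(y)
\end{equation}
is constant on $\Sigma$. Potentials of this kind are used in \cite{KoP87,DKT01,KiP02}. The touching argument in the next proof goes back to Marstrand \cite{Mar64}.

\begin{lemma}\label{l:onepoint}
If $\mu$ is locally uniformly distributed, then some nonempty relatively open subset of $\Sigma$ is a $C^\infty$ submanifold.
\end{lemma}

\begin{proof}
Consider pairs $(U,M)$, where $U$ is an open set meeting $\Sigma$ and $M$ is an embedded $C^\infty$ submanifold containing $\Sigma\cap U$. We allow $M=U$. Choose a pair with $\dim M$ minimal. If a smooth function on an open subset of $M\cap U$ is constant on $\Sigma$, then its differential vanishes on $\Sigma$, since otherwise a level set would contradict minimality. Applying this twice, the first and second derivatives of $u_r|_M$ vanish on $\Sigma\cap U$.

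Suppose that $\Sigma\cap U$ is not open in $M$. Then, in a chart of $M$, some open ball misses $\Sigma$ and has a point $x_0\in\Sigma\cap U$ on its boundary. Let $\mu_r$ be the image of $g(r)^{-1}\mu|_{B(x_0,r)}$ under $y\mapsto(y-x_0)/r$, and let $\mu_0$ be a weak limit of $\mu_r$ along a sequence $r\to0$. A covering argument gives $g(r)\le5^{n+1}g(r/2)$, so $\mu_0(B(0,1))>0$. Moreover, $\mu_0$ is supported in a half-space $\{y\in T_{x_0}M:y\cdot\tau\ge0\}$, where $\tau\in T_{x_0}M$ is a unit vector.

Differentiate $u_r$ twice along a curve $x_0+t\tau+\frac12t^2\kappa+O(t^3)$ in $M$. This gives
\begin{gather*}
\int f_0'(|y|^2)\,y\cdot\tau\,d\mu_r=0,\\
\int\Big(2f_0''(|y|^2)(y\cdot\tau)^2+f_0'(|y|^2)(1-r\,y\cdot\kappa)\Big)\,d\mu_r=0.
\end{gather*}
In the limit, the first identity forces $y\cdot\tau=0$ for $\mu_0$-a.e.\ $y\in B(0,1)$. The second then becomes $\int f_0'(|y|^2)\,d\mu_0=0$, which is false.
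\end{proof}

\begin{proof}[Proof of Theorem \ref{t:lud}]
Let $M$ be the submanifold given by Lemma \ref{l:onepoint}, and let $k=\dim M$. If $k=0$, then $g$ is constant near $0$. Hence every point of $\Sigma$ is isolated and carries the same mass, and we are done. So let $k\ge1$. After enlarging the ambient space if necessary, we may assume $k\le n$.

For $\psi\in C_c(M)$, Fubini's theorem gives, as $r\to0$,
$$
g(r)\int_M\psi\,d\HH^k=\int\!\!\int_{M\cap B(y,r)}\psi\,d\HH^k\,d\mu(y)=w_kr^k\Big(\int_M\psi\,d\mu+o(1)\Big).
$$
Therefore $g(r)/(w_kr^k)$ tends to some $c\in(0,\infty)$, and $\mu|_M=c\,\HH^k|_M$. Fix $x_1\in M$. By the Morse lemma there are smooth coordinates $z$ on $M$ in which $|y-x_1|^2=|z|^2$. Thus, for small $r$,
\begin{equation}\label{e:morse}
g(r)=\mu(B(x_1,r))=\int_{|z|<r}J(z)\,dz
\end{equation}
with $J$ smooth. The odd terms in the Taylor expansion of $J$ integrate to zero. So $\mu$ has $k$-density expansions of all orders, with constant coefficients and $a_0=c$. Theorem \ref{t:smooth} now gives every assertion but the last.

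If $\mu$ is globally uniformly distributed, then $\Sigma$ is a real analytic variety by \cite{KiP02}. A germ of real analytic set which is a $C^\infty$ submanifold is a real analytic submanifold \cite[Chapter VI, Proposition 3.11]{Mal67}, and this finishes the proof.
\end{proof}

\section{Proof of Theorem \ref{t:smooth}: Smoothness from density expansions}\label{s:smooth}

We begin with notation. For a real $\chi\in C_c^\infty((0,\infty))$, the operator $\chi(-\Delta)$ on $\R^k$ is convolution with the radial Schwartz function
$$
f_\chi(|z|^2)=(2\pi)^{-k}\int\chi(|\xi|^2)e^{iz\cdot\xi}\,d\xi,
$$
all of whose moments vanish. The function $f_\chi$ is smooth on $[0,\infty)$. An integration by parts shows that $\nabla_z[f_{\chi'}(|z|^2)]=\frac12zf_\chi(|z|^2)$, that is,
\begin{equation}\label{e:shift}
(f_{\chi'})'=\tfrac14f_\chi.
\end{equation}
Fix a real $\theta\in C_c^\infty((\frac14,4))$ with $\sum_{j\in\Z}\theta(4^{-j}s)=1$ for $s>0$, and let $P_j=\theta(-4^{-j}\Delta)$. Given $0<\beta<\sigma$, put
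$$
\lambda_j=\max\{2^{-\beta j},2^{-\sigma j}\},\qquad j\in\Z.
$$
We call $(\psi,\zeta)$ a {\bf separated pair} if, for some $a>0$, the function $\psi$ is in $C_c^\infty((a^2,\infty))$ and $\zeta$ is a Schwartz function on $\R^k$ with $\supp\widehat\zeta\subset B(0,a)$. Both are real valued.

The proof rests on the following Liouville theorem, in which the dimension of the target plays no role.

\begin{lemma}[Key lemma]\label{l:key}
Let $v:\R^k\to\R^{n+1-k}$ be continuous, of polynomial growth, and such that $\|P_jv\|_\infty\le C2^{-j}\lambda_j$ for all $j\in\Z$. Suppose that there is an integer $N\ge0$ such that
\begin{equation}\label{e:key}
\int\zeta\;v\cdot\psi^{(N)}(-\Delta)v\,dx=0\quad\text{for every separated pair }(\psi,\zeta).
\end{equation}
Then $P_jv=0$ for all $j\in\Z$.
\end{lemma}

Its proof is postponed to Section \ref{s:key}.

\begin{proof}[Proof of Theorem \ref{t:smooth}]
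Since $\alpha>2$, the expansion \eqref{e:exp} implies the hypothesis of Theorem A with $\gamma=1$. Fix a point of $\Reg$ and move it to the origin. After a rotation, $\mu$ agrees near $0$ with the image of $m(x)\,dx$ under $x\mapsto(x,\varphi(x))$, where
$$
\varphi\in C_c^{1,\beta}(\R^k;\R^{n+1-k}),\qquad m\in C_c^\beta(\R^k),\qquad 0<\beta<1,
$$
and $\varphi(0)=0$, $\nabla\varphi(0)=0$, $m(0)>0$. Put $\sigma=\alpha/2$ and
\begin{equation}\label{e:apriori}
e_j(x)=2^j|P_j\varphi(x)|+|P_jm(x)|,\quad\text{so that}\quad e_j\le C2^{-\beta j}\ \text{ for }j\in\Z.
\end{equation}
We claim that for some $\rho>0$,
\begin{equation}\label{e:goal}
\sup_{j\in\Z}\ \sup_{|x|<\rho}2^{\sigma j}e_j(x)<\infty.
\end{equation}
By the Littlewood--Paley description of the classes $C^s$, this gives $\varphi\in C^{1+\sigma}$ and $m\in C^\sigma$ near $0$. Since $a_0$ is $m$ divided by the area element of the graph, the theorem follows. Suppose that \eqref{e:goal} fails for every $\rho>0$.

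\medskip
\noindent\emph{Step 1: Choice of points and scales.}
For $\nu=1,2,\ldots$ and $T\ge1$, let $d(x)=(2/\nu-|x|)_+$ and
$$
W(j,x)=2^{\beta j}\min\big\{T,(1+2^jd(x))^{\sigma-\beta}\big\}.
$$
The supremum of $W(j,x)e_j(x)$ is finite by \eqref{e:apriori}. It tends to infinity with $T$, because \eqref{e:goal} fails for $\rho=1/\nu$. So we can choose $T$, an integer $i$ and a point $x_\nu$, all depending on $\nu$, such that
\begin{equation}\label{e:select}
W(i,x_\nu)e_i(x_\nu)\ge\tfrac12\sup_{j,x}W(j,x)e_j(x)\ge\nu.
\end{equation}
By \eqref{e:apriori}, $2^id(x_\nu)\to\infty$ as $\nu\to\infty$. In particular $x_\nu\to0$ and $i\to\infty$. Write $r=2^{-i}$ and $\eps=e_i(x_\nu)$. Since $W(i,x_\nu)\le C2^{\sigma i}$,
\begin{equation}\label{e:sizes}
\nu r^\sigma/C\le\eps\le Cr^\beta,\qquad\text{and hence}\qquad\eps\to0,\quad r^\alpha=o(\eps^2).
\end{equation}

Define $\varphi_\nu(x)=r^{-1}\varphi(x_\nu+rx)$ and $m_\nu(x)=m(x_\nu+rx)$. By \eqref{e:select},
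\begin{equation}\label{e:ratio}
\begin{aligned}
2^j|P_j\varphi_\nu(x)|+|P_jm_\nu(x)|&=e_{i+j}(x_\nu+rx)\\
&\le2\eps\,2^{-\beta j}\max\Big\{1,\frac{1+2^id(x_\nu)}{1+2^{i+j}d(x_\nu+rx)}\Big\}^{\sigma-\beta}.
\end{aligned}
\end{equation}
Since $d$ is $1$-Lipschitz, the quotient is at most $1+|x|$ if $j\ge0$, and at most $2^{-j}(1+2^j|x|)$ if $j<0$. Each $P_j$ is reproduced by convolution with a Schwartz kernel at scale $2^{-j}$. Differentiating that kernel, we get for every multi-index $\gamma$
\begin{equation}\label{e:envelope}
2^j|\partial^\gamma P_j\varphi_\nu(x)|+|\partial^\gamma P_jm_\nu(x)|\le C_\gamma\,\eps\,\lambda_j2^{j|\gamma|}(1+|x|)^\sigma.
\end{equation}

\medskip
\noindent\emph{Step 2: The blow-up limit.}
Fix an integer $D>\sigma$. Let $p_\nu$ and $q_\nu$ be the Taylor polynomials of order $D$ at $0$ of $\sum_{j<0}P_j\varphi_\nu$ and $\sum_{j<0}P_jm_\nu$, and write
$$
\varphi_\nu=p_\nu+\eps v_\nu,\qquad m_\nu=q_\nu+\eps h_\nu.
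$$
Sum \eqref{e:envelope} over $j<0$ with $|\gamma|=D+1$, and use it for $j\ge0$ with $|\gamma|\le2$. This gives
\begin{equation}\label{e:growth}
\|v_\nu\|_{C^{1,\beta}(B(0,R))}+\|h_\nu\|_{C^\beta(B(0,R))}\le CR^M\quad\text{for }R\ge1.
\end{equation}
Here and below $C$ and $M$ are independent of $\nu$ and may increase from line to line. Along a subsequence, $v_\nu\to v$ and $h_\nu\to h$ locally uniformly.

The operators $P_j$ annihilate polynomials, so $\eps^{-1}P_j\varphi_\nu\to P_jv$ and $\eps^{-1}P_jm_\nu\to P_jh$ pointwise. For fixed $j$ and $x$, the quotient in \eqref{e:ratio} tends to $2^{-j}$, because $2^id(x_\nu)\to\infty$. Consequently
\begin{equation}\label{e:limit}
\|P_jv\|_\infty\le2\cdot2^{-j}\lambda_j,\qquad|P_0v(0)|+|P_0h(0)|=1.
\end{equation}

We also need to know that the polynomials become flat. Write $p_\nu(x)=p_\nu(0)+L_\nu x+\widetilde p_\nu(x)$, where $L_\nu=\nabla p_\nu(0)$. By \eqref{e:apriori},
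$$
L_\nu=\nabla\varphi(x_\nu)+O(r^\beta)\to0,\qquad q_\nu(0)=m(x_\nu)+O(r^\beta)\to m(0).
$$
Again by \eqref{e:apriori}, the coefficients of $\widetilde p_\nu$ and of $q_\nu-q_\nu(0)$ are at most $C\sum_{j<0}2^{-\beta(i+j)}2^j\le Cr^\beta$. They may still be much larger than $\eps$, which is why we need exact cancellations in Step 4.

\medskip
\noindent\emph{Step 3: Use of the density expansion.}
Fix an integer $N\ge2$ with $N\beta\ge\alpha$. Let $(\psi,\zeta)$ be a separated pair, with parameter $a$, and let $f=f_{\psi^{(N)}}$. By \eqref{e:shift},
\begin{equation}\label{e:derivs}
f^{(l)}=4^{-l}f_{\psi^{(N-l)}}\quad\text{for }0\le l\le N.
\end{equation}
Consider
$$
I_\nu(x)=\int f\big(|x-y|^2+|\varphi_\nu(x)-\varphi_\nu(y)|^2\big)\,m_\nu(y)\,dy.
$$
Let $r_1>0$ be small and fixed, let $|x|\le r_1/r$, and let $X\in\Sigma$ be the point of the graph above $x_\nu+rx$. Up to errors smaller than any power of $r$, the quantity $I_\nu(x)$ equals $r^{-k}\int_{B(X,r_1)}f(|X-Y|^2/r^2)\,d\mu(Y)$, and hence also
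$$
-r^{-k}\int_0^{r_1}\frac{d}{ds}\big[f(s^2/r^2)\big]\,\mu(B(X,s))\,ds.
$$
Insert \eqref{e:exp}. Up to the same kind of error, the term containing $a_j(X)$ contributes a multiple of $\int f(|z|^2)|z|^{2j}\,dz=0$. The remainder contributes $O(r^\alpha)$. Since $I_\nu$ is also uniformly bounded on $\R^k$, we conclude that
\begin{equation}\label{e:small}
|I_\nu(x)|\le Cr^\alpha(1+|x|)^\alpha\quad\text{for all }x\in\R^k.
\end{equation}

\medskip
\noindent\emph{Step 4: The limit equations.}
Write $z=x-y$ and $\delta F=F(x)-F(y)$. The argument of $f$ in $I_\nu$ is $|z|^2+|L_\nu z|^2+E$, where $E=E_0+\eps E_1+\eps^2E_2$ and
$$
E_0=2L_\nu z\cdot\delta\widetilde p_\nu+|\delta\widetilde p_\nu|^2,\qquad
E_1=2(L_\nu z+\delta\widetilde p_\nu)\cdot\delta v_\nu,\qquad
E_2=|\delta v_\nu|^2.
$$
By Step 2 and \eqref{e:sizes}, $|E|\le Cr^\beta(1+|x|+|z|)^M$. Expand $f$ about $|z|^2+|L_\nu z|^2$ to order $N-1$. The intermediate point in the remainder is at least $|z|^2$, and $f^{(N)}$ decays rapidly. Since $N\beta\ge\alpha$, we obtain
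$$
I_\nu(x)=\sum_{l<N}\frac1{l!}\int K_l(z)\,E^l\,\big(q_\nu(y)+\eps h_\nu(y)\big)\,dy+O\big(r^\alpha(1+|x|)^M\big),
$$
where $K_l(z)=f^{(l)}(|z|^2+|L_\nu z|^2)$. Collecting the explicit powers of $\eps$ and using \eqref{e:growth},
\begin{equation}\label{e:collect}
I_\nu=J^0_\nu+\eps J^1_\nu+\eps^2J^2_\nu+O\big((\eps^3+r^\alpha)(1+|x|)^M\big),
\end{equation}
where each $J^l_\nu$ is bounded by $C(1+|x|)^M$.

Let $G=\mathrm{Id}+L_\nu^TL_\nu$. By \eqref{e:derivs}, $\widehat K_l(\xi)$ is a multiple of $\psi^{(N-l)}(\xi\cdot G^{-1}\xi)$. As $G\ge\mathrm{Id}$, it vanishes for $|\xi|\le a$. Therefore, for every polynomial $\Pi$,
\begin{equation}\label{e:cancel}
\int K_l(x-y)\Pi(x,y)\,dy=0,\qquad\int\zeta(x)K_l(x-y)\Pi(x,y)\,dx=0.
\end{equation}
The first identity shows that $J^0_\nu=0$. The integrand of $J^1_\nu$ is a finite sum of terms $K_l(x-y)\Pi(x,y)F$, where $F$ is $h_\nu(y)$, a component of $v_\nu(y)$, or a component of $v_\nu(x)$. In each case $F$ depends on only one of the two variables. So \eqref{e:cancel} and Fubini's theorem give $\int\zeta J^1_\nu\,dx=0$. Combining these facts with \eqref{e:sizes}, \eqref{e:small} and \eqref{e:collect}, we find
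$$
J^1_\nu\to0\ \text{ pointwise},\qquad\int\zeta J^2_\nu\,dx\to0.
$$

On the other hand, $E_0$ and $E_1$ tend to $0$ pointwise, and $q_\nu\to m(0)$. By dominated convergence,
$$
J^1_\nu\to\psi^{(N)}(-\Delta)h,\qquad J^2_\nu(x)\to m(0)\int f'(|x-y|^2)\,|v(x)-v(y)|^2\,dy.
$$
Thus $\psi^{(N)}(-\Delta)h=0$ for every $\psi\in C_c^\infty((0,\infty))$. We can make $\psi^{(N)}$ nonzero at any given point of $(0,\infty)$, so $\widehat h$ is supported at the origin and $P_0h=0$.

Finally, expand $|v(x)-v(y)|^2$ and integrate the limit of $J^2_\nu$ against $\zeta$. The terms $|v(x)|^2$ and $|v(y)|^2$ drop out, exactly as in \eqref{e:cancel}. By \eqref{e:derivs}, the cross term gives
$$
\int\zeta\;v\cdot\psi^{(N-1)}(-\Delta)v\,dx=0.
$$
This holds for every separated pair, so $P_0v=0$ by Lemma \ref{l:key}. We have contradicted \eqref{e:limit}.
\end{proof}

\subsection{Proof of the Key lemma: Lemma \ref{l:key}}\label{s:key}

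We first show that \eqref{e:key} holds with $N=0$, so that nonnegative multipliers become available. Let $(\chi,\zeta)$ be a separated pair. Let $\Theta$ be the $N$-fold primitive of $\chi$ that vanishes near $0$. For large arguments it is a polynomial of degree less than $N$. Take a smooth $\kappa$ equal to $1$ on $[0,1]$ and to $0$ on $[2,\infty)$, and put $\psi(s)=\Theta(s)\kappa(s/U)$. Then $(\psi,\zeta)$ is a separated pair, and for large $U$,
$$
\psi^{(N)}(s)=\chi(s)+\chi_U(s/U),
$$
where $\chi_U$ is supported in $[1,2]$ and is $O(1/U)$ together with each of its derivatives. The operator $\chi_U(-\Delta/U)$ only sees the boundedly many $P_jv$ with $4^j$ comparable to $U$. Hence $\chi_U(-\Delta/U)v\to0$ uniformly as $U\to\infty$, and \eqref{e:key} gives $\int\zeta\,v\cdot\chi(-\Delta)v\,dx=0$.

Apply this with $\chi(s)=\theta(4^{-j}s)^2$ and $\supp\widehat\zeta\subset B(0,2^{j-2})$. The Fourier transform of $\zeta P_j^2v$ is supported in $\{2^{j-2}\le|\xi|\le2^{j+2}\}$, so we may replace the first factor $v$ by $\widetilde v_j=\sum_{|l-j|\le3}P_lv$:
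\begin{equation}\label{e:positive}
\int\zeta\;\widetilde v_j\cdot P_j^2v\,dx=0.
\end{equation}
The function $\widetilde v_j\cdot P_j^2v$ is bounded. By averaging over translates of $\zeta$, we see that \eqref{e:positive} still holds when $\zeta$ is replaced by its convolution with any integrable function.

Choose a nonzero Schwartz function $\eta\ge0$ with $\supp\widehat\eta\subset B(0,\frac14)$, and let $\zeta_*=\eta*(1+|x|)^{-k-1}$. Then $\zeta_*$ is comparable to $(1+|x|)^{-k-1}$, and $|\nabla\zeta_*|\le C\zeta_*$. For $\Lambda\ge1$ put
$$
\zeta_j(x)=2^{jk}\zeta_*(2^jx/\Lambda),\qquad\mathcal E_j=\int\zeta_j|P_jv|^2\,dx.
$$
From now on, constants do not depend on $j$ or $\Lambda$. We have
$$
|\zeta_j(x)-\zeta_j(y)|\le C\Lambda^{-1}(1+2^j|x-y|)^{k+2}\,\zeta_j(x)^{1/2}\zeta_j(y)^{1/2}.
$$
The operator $P_j$ is symmetric and $P_j\widetilde v_j=P_jv$. So \eqref{e:positive}, with weight $\zeta_j$, can be written as
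$$
\mathcal E_j=\iint2^{jk}f_\theta(4^j|x-y|^2)\big(\zeta_j(x)-\zeta_j(y)\big)\,\widetilde v_j(y)\cdot P_jv(x)\,dy\,dx.
$$
By Young's inequality, the right-hand side is at most $C\Lambda^{-1}\mathcal E_j^{1/2}(\int\zeta_j|\widetilde v_j|^2)^{1/2}$. Since $\zeta_j$ and $\zeta_l$ are comparable for $|l-j|\le3$, it follows that
$$
\mathcal E_j\le C\Lambda^{-2}\max_{|l-j|\le3}\mathcal E_l.
$$
The quantity $S=\sup_j4^j\lambda_j^{-2}\mathcal E_j$ is finite by hypothesis, and we have shown that $S\le C\Lambda^{-2}S$. For large $\Lambda$ this forces $S=0$. As $\zeta_j>0$, every $P_jv$ vanishes. \qed

\section{Proof of Theorem \ref{t:analytic}: Analyticity in codimension one}\label{s:analytic}

In this section $\mu$ is locally $n$-uniform in $\R^{n+1}$. Thus $\mu=\HH^n|_\Sigma$ and $\Reg$ is a smooth hypersurface. We write $A$ for its second fundamental form and $H=\operatorname{tr}A$.

We use two known facts. First, smooth solutions of real analytic elliptic systems are real analytic \cite{Mor58}. Second, suppose that $r_j\to0$ and $\dist(x_j,\Sigma)\le Cr_j$. Then a subsequence of the measures $r_j^{-n}\mu(x_j+r_j\,\cdot)$ converges to a globally $n$-uniform measure, and the supports converge locally in the Hausdorff sense. By \cite{KoP87}, the limit support is a hyperplane or a congruent copy of $\Cone\times\R^{n-3}$.

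\subsection{The regular set}

The identity in the next lemma is from \cite{KoP87}. The following coefficient of the same expansion supplies an elliptic equation.

\begin{lemma}\label{l:regular}
We have $H^2=2|A|^2$ on $\Reg$, and $\Reg$ is real analytic.
\end{lemma}

\begin{proof}
Near a given point, write $\Reg$ as the graph of $\varphi$ over its tangent plane, and let $\varphi_l$ be the term of degree $l$ in the Taylor series of $\varphi$. As $t\to0$,
$$
(4\pi t)^{-n/2}\int_{|y|<\delta}e^{-(|y|^2+\varphi^2)/4t}\sqrt{1+|\nabla\varphi|^2}\,dy=1+c_1t+c_2t^2+O(t^3).
$$
By local uniformity the left-hand side is $1$ up to an exponentially small error. So $c_1=c_2=0$ at every point of $\Reg$.

Each $c_j$ is a universal $O(n)$-invariant polynomial in the $\varphi_l$. It is even in $\varphi$, and it is homogeneous of weight $2j$ when $\varphi_l$ is given weight $l-1$. Let $\mathbb E$ denote the average against $(4\pi t)^{-n/2}e^{-|y|^2/4t}\,dy$. Then
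$$
c_1t=\mathbb E\Big[\frac{|\nabla\varphi_2|^2}2-\frac{\varphi_2^2}{4t}\Big]=\frac t4\big(2|A|^2-H^2\big).
$$
The only part of $c_2t^2$ involving derivatives of order greater than three is $\mathbb E[\nabla\varphi_2\cdot\nabla\varphi_4-\varphi_2\varphi_4/2t]$. Gaussian integration by parts gives
\begin{align*}
\mathbb E[\nabla\varphi_2\cdot\nabla\varphi_4]&=2t^2\langle A,\nabla^2\Delta\varphi(0)\rangle,\\
\mathbb E[\varphi_2\varphi_4]&=2t^3\langle A,\nabla^2\Delta\varphi(0)\rangle+\tfrac12t^3H\Delta^2\varphi(0).
\end{align*}
At the origin, $\nabla A=\nabla^3\varphi$, and $\nabla^2A-\nabla^4\varphi$ is cubic in $A$. Hence, modulo invariant polynomials in $A$ and $\nabla A$,
$$
c_2\equiv\langle A,\Delta_\Reg A\rangle-\tfrac14H\Delta_\Reg H,\qquad
\Delta_\Reg c_1\equiv\langle A,\Delta_\Reg A\rangle-\tfrac12H\Delta_\Reg H.
$$
Subtracting, we find that $H\Delta_\Reg H$ equals an invariant polynomial in $A$ and $\nabla A$. In a fixed graph chart this is a real analytic fourth order equation, which is elliptic where $H\ne0$. So $\Reg$ is analytic near such points. If $H$ vanishes at a point, then the component of that point is a hyperplane by \cite[Theorem 1.1]{EG25}.
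\end{proof}

\subsection{The singular set}

Assume now that $\Sing\ne\emptyset$, so that $n\ge3$.

\begin{lemma}\label{l:normalform}
The set $\Sing$ is a smooth submanifold of dimension $n-3$. Near any of its points there are a smooth orthonormal normal frame $e_1(p),\ldots,e_4(p)$ and a smooth diffeomorphism
$$
\Phi(p,x)=p+\sum_{l=1}^4x_le_l(p)+O(|x|^2),\qquad p\in\Sing,\quad x\in\R^4\text{ small},
$$
with $\Phi(p,x)-p$ normal to $\Sing$ at $p$, such that $\Phi(p,x)\in\Sigma$ if and only if $x\in\Cone$.
\end{lemma}

\begin{proof}
Let $u$ be the potential $u_1$ from \eqref{e:potential} minus its value on $\Sigma$. For $p\in\Sigma$, local uniformity gives
$$
\Delta u(p)=\int_{\R^n}\big(4|z|^2f_0''(|z|^2)+2(n+1)f_0'(|z|^2)\big)\,dz=2\int_{\R^n}f_0'(|z|^2)\,dz\ne0.
$$
If $\nabla u(p)\ne0$, then all tangent measures at $p$ are supported in a hyperplane, so $p\in\Reg$.

Now let $p\in\Sing$, so that $\nabla u(p)=0$. The nonzero quadratic form $\nabla^2u(p)$ vanishes on the support of a nonflat tangent measure, which is congruent to $\Cone\times\R^{n-3}$. A quadratic polynomial vanishing on $\Cone\times\R^{n-3}$ is a multiple of $Q$. Hence, after a rotation, the quadratic Taylor polynomial of $u$ at $p$ is $cQ$ with $c\ne0$. By the Morse lemma with parameters, there are smooth coordinates $(x,y)\in\R^4\times\R^{n-3}$ centered at $p$, whose differential at $p$ is an isometry, in which
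$$
u=c\,(Q(x)+h(y)),\qquad h(y)=O(|y|^3).
$$

Work in a box $\{|x|<\delta,\ |y|<\delta'\}$ on which $|h|<\delta^2/4$. Let $\mathcal N$ be the part of $\{u=0\}$ in this box where $x\ne0$. On $\mathcal N$ we have $\nabla u\ne0$, so $\Sigma\cap\mathcal N\subset\Reg$. Thus $\Sigma\cap\mathcal N$ is both open and closed in the hypersurface $\mathcal N$. The set $\mathcal N\cap\{|x|=\delta/2\}$ has two components, distinguished by the sign of $x_4$. Every point of $\mathcal N$ with $\pm x_4\ge0$ can be joined to the corresponding component within its slice $y=\mathrm{const}$. The nonflat tangent measure shows that $\Sigma\cap\mathcal N$ contains points with $x_4$ of each sign. So $\mathcal N\subset\Sigma$, and by taking closures $\Sigma=\{u=0\}$ in the box.

We claim that $h=0$ near $0$. Otherwise, take $y_j\to0$ with $h(y_j)\ne0$, and rescale about $(0,y_j)$ by $r_j=|h(y_j)|^{1/2}+|\nabla h(y_j)|\to0$. Since $\nabla^2h(0)=0$, along a subsequence
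$$
Q(x)+r_j^{-2}h(y_j+r_jy)\to Q(x)+a\cdot y+b\quad\text{in }C^1_{\rm loc},\qquad|a|+|b|^{1/2}=1.
$$
The limit has nonvanishing gradient on its zero set, so the rescaled supports converge to this zero set. It is smooth and is not a hyperplane, which contradicts \cite{KoP87}.

Thus $\Sigma=\{Q(x)=0\}$ and $\Sing=\{x=0\}$ near $p$. At each point of $\Sing$, the Hessian of $u$ has kernel $T\Sing$ and is orthogonally equivalent to that of $cQ$, with the same $c$ because $\Delta u$ is constant on $\Sigma$. Let $e_4$ be a smooth unit eigenvector field for its simple eigenvalue $2c$, and complete it to an orthonormal normal frame. Then
\begin{equation}\label{e:fiber}
u\Big(p+\sum_lx_le_l(p)\Big)=cQ(x)+O(|x|^3),
\end{equation}
and the Morse lemma with parameter $p$ gives $\Phi$.
\end{proof}

Define $\Cone_p=\{p+\sum_lx_le_l(p):x\in\Cone\}$. This cone depends only on $p$, the normal space at $p$, and the axis $e_4(p)$. We now show that the error term in $\Phi$ can be dropped.

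\begin{lemma}\label{l:cones}
For $p\in\Sing$ and $|x|$ small, locally uniformly in $p$, the point $p+\sum_lx_le_l(p)$ belongs to $\Sigma$ if and only if $x\in\Cone$.
\end{lemma}

\begin{proof}
It suffices to prove ``only if''. Indeed, for small $x'=(x_1,x_2,x_3)\ne0$, the function \eqref{e:fiber} has a small positive zero and a small negative zero in $x_4$. These give points of $\Sigma$, so the zeros must then be $\pm|x'|$.

Suppose that points $X_j\in\Sigma\setminus\Sing$ converge to a point of $\Sing$ and satisfy $X_j\notin\Cone_{p_j}$, where $p_j$ is the point of $\Sing$ nearest to $X_j$. Let $\rho_j=|X_j-p_j|$. For each $j$, apply a rigid motion taking $p_j$ to $0$ and the normal frame at $p_j$ to the standard basis of $\R^4\times\{0\}$. We regard $\mathbb S^2$ as the unit sphere in $e_4^\perp\subset\R^4$. By Lemma \ref{l:normalform}, along a subsequence $\xi_j=X_j/\rho_j$ converges to $(e_4+\omega_0)/\sqrt2$ for some $\omega_0\in\mathbb S^2$.

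Let $p_j(y)$ be the point of $\Sing$ above $y\in\R^{n-3}=T_0\Sing$. For $\omega\in\mathbb S^2$ and $\tau\in\R$, put
$$
D_j(y,\omega,\tau)=\Big|\rho_j^{-1}\Phi\Big(p_j(\rho_jy),\ \rho_j\tau\,\frac{e_4+\omega}{\sqrt2}\Big)-\xi_j\Big|^2.
$$
This is the rescaled squared distance from $X_j$ on $\Sigma$. The variables $(y,\omega,\tau)$ with $\tau\ne0$ are coordinates on $\Reg$, while $\tau=0$ corresponds to $\Sing$. A fixed compact set of these variables covers $\Sigma\cap B(X_j,2\rho_j)$ for large $j$. Smoothly on compact sets,
$$
D_j\to D=|y|^2+\tau^2-\tau(1+\omega\cdot\omega_0)+1.
$$

Since $D_j(y,\omega,0)$ does not depend on $\omega$, the quotient $\tau^{-1}\nabla_\omega D_j$ is smooth and converges smoothly too. Consider the system
\begin{equation}\label{e:critical}
\nabla_yD_j=0,\qquad\tau^{-1}\nabla_\omega D_j=0,\qquad\partial_\tau D_j=0.
\end{equation}
The limit system has exactly two solutions, $(0,\omega_0,1)$ and $(0,-\omega_0,0)$, and both are nondegenerate. So for large $j$ there are exactly two solutions of \eqref{e:critical} in our compact set, both nondegenerate. One of them is the point $X_j$. Call the other $(y_*,\omega_*,\tau_*)$; it tends to $(0,-\omega_0,0)$.

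Suppose first that $\tau_*=0$. The strictly convex function $D_j(\cdot,\omega_*,0)$ has its minimum at $y=0$, by the choice of $p_j$, so $y_*=0$. The last two equations in \eqref{e:critical} then say that $\xi_j\in\R^4$ is orthogonal to $T_{\omega_*}\mathbb S^2$ and to $e_4+\omega_*$. Hence $\xi_j$ is parallel to $e_4-\omega_*$, and $X_j\in\Cone_{p_j}$, contrary to assumption.

Therefore $\tau_*\ne0$, and the second solution is a nondegenerate critical point of $D_j$ on $\Reg$. We claim that its critical value $D_*$, which tends to $1$, is less than $1$. Solve the first two equations of \eqref{e:critical} for $(y,\omega)$ near $(0,-\omega_0)$, as functions of $\tau\in[-\frac12,\frac12]$. Along this curve $D_j$ converges in $C^2$ to $\tau^2+1$, so it is strictly convex. It is critical at $\tau_*\ne0$ and equals $1$ at $\tau=0$. This proves the claim.

The ball $B(X_j,\rho_j)$ does not meet $\Sing$. Take $\kappa\in C_c^\infty((\frac12,1))$ with $\kappa(D_*)\ne0$, and consider
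$$
F(\lambda)=\int\kappa\big(|Y-X_j|^2/\rho_j^2\big)\,e^{i\lambda|Y-X_j|^2/\rho_j^2}\,d\mu(Y).
$$
The amplitude is compactly supported in the smooth manifold $\Reg$. On its support the phase has exactly one critical point, which is nondegenerate. By stationary phase, $\lambda^{n/2}|F(\lambda)|$ has a positive limit as $\lambda\to\infty$. But $\rho_j<1$, so by local uniformity $F(\lambda)$ is a constant multiple of $\int\kappa(s)s^{n/2-1}e^{i\lambda s}\,ds$, which decays faster than any power of $\lambda$. This is a contradiction.
\end{proof}

\begin{proof}[Proof of Theorem \ref{t:analytic}]
Part (1) is Lemma \ref{l:regular}. By Lemma \ref{l:cones}, $\Sigma$ is determined near $\Sing$ by the submanifold $\Sing$ and the axis field $e_4$. We derive elliptic equations for both from the identity $H^2-2|A|^2=0$. If $n=3$, then $\Sing$ is discrete and this step is not needed.

Fix a point of $\Sing$ and normalize by a rigid motion as in the last proof. Then $\Sing$ is the graph of a function $z:\R^{n-3}\to\R^4$ with Taylor series $z_2+z_3+\cdots$. Let $b(y)\in\R^3$ consist of the first three coordinates of the axis at the point above $y$, with Taylor series $b_1+b_2+\cdots$. The axis is a unit normal vector, so it is determined by $z$ and $b$.

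The rescaled set $\Sigma_\rho=\rho^{-1}\Sigma$ is the union of cones built from $\rho^{-1}z(\rho y)$ and $b(\rho y)$, and these functions are smooth in $\rho$ up to $\rho=0$. Parametrize $\Sigma_0=\Cone\times\R^{n-3}$ by $(\tau(e_4+\omega)/\sqrt2,\,y)$, with unit normal $\eta=(e_4-\omega)/\sqrt2$. Near $\tau=1$, $y=0$, the hypersurface $\Sigma_\rho$ is the normal graph over $\Sigma_0$ of a function $\rho v_1+\rho^2v_2+O(\rho^3)$. To first order, translating $\Cone$ by $z$ moves it by $z\cdot\eta$ in the normal direction, and tilting its axis to $e_4+b$ moves it by $-\tau\,\omega\cdot b$. Hence
$$
v_1=z_2(y)\cdot\eta-\tau\,\omega\cdot b_1(y),\qquad
v_2=z_3(y)\cdot\eta-\tau\,\omega\cdot b_2(y)+\widetilde v_2,
$$
where $\widetilde v_2$ is a universal quadratic expression in the coefficients of $z_2$ and $b_1$.

The principal curvatures of $\Sigma_0$ are $1/\tau$ in the two directions of $\mathbb S^2$, and $0$ in the others. So the linearization of $H^2-2|A|^2$ at $\Sigma_0$ is
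$$
\mathcal Lv=2H(\Delta v+|A|^2v)-4\langle A,\nabla^2v\rangle-4v\operatorname{tr}A^3=\frac4\tau\big(\partial_\tau^2v+\Delta_yv\big).
$$
At order $\rho$, the identity $H^2-2|A|^2=0$ on $\Sigma_\rho$ reads $\mathcal Lv_1=0$. That is, $\Delta z(0)\cdot(e_4-\omega)=0$ for all $\omega\in\mathbb S^2$, so $\Delta z(0)=0$. The point was arbitrary, so $\Sing$ is minimal, and therefore real analytic.

At order $\rho^2$, the same identity says that $\mathcal Lv_2$ is a universal quadratic expression in $v_1$ and its derivatives. Evaluating at $\tau=1$, $y=0$ and $\omega=e_1,e_2,e_3$, we find that
\begin{equation}\label{e:axis}
\Delta b(0)\ \text{ is a universal polynomial in }\ \nabla b(0),\ \nabla^2z(0),\ \nabla^3z(0).
\end{equation}
Here $\Delta b(0)$ is the projection of $\Delta_\Sing e_4$ onto the orthogonal complement of $e_4$ in the normal space. Now take a real analytic orthonormal normal frame of $\Sing$ in which the axis has coordinates $(B,\sqrt{1-|B|^2})$, with $B$ small and $\R^3$-valued. The normalizing rigid motion can be chosen to depend analytically on the point and on $B$. So \eqref{e:axis}, which holds at every point, is a system
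$$
\Delta_\Sing B=\Psi(p,B,\nabla B)
$$
with $\Psi$ real analytic. Thus $B$, and with it the axis, is real analytic.

Complete the axis to a real analytic orthonormal normal frame. By Lemma \ref{l:cones}, the analytic local diffeomorphism $(p,x)\mapsto p+\sum_lx_le_l(p)$ takes $\Sing\times\Cone$ onto $\Sigma$ near $\Sing$. This proves (2), and together with (1) it shows that $\Sigma$ is a real analytic variety.

Finally, let $\ell\subset\Cone_p$ be a line through $p$. The interior of $\ell\cap\Sigma$ in $\ell$ is nonempty by Lemma \ref{l:cones}, and it is closed because $\Sigma$ is a real analytic variety. So $\ell\subset\Sigma$, which proves (3).
\end{proof}

\begin{proof}[Proof of Corollary \ref{c:ucp}]
By Theorem \ref{t:analytic}, each point of $\Sigma$ has arbitrarily small neighborhoods in $\Sigma$ that are images of connected analytic manifolds under analytic maps. At a point of $\Reg$ use a chart. At a point of $\Sing$ use $(p,\omega,\tau)\mapsto p+\tau\big(e_4(p)+\sum_{l\le3}\omega_le_l(p)\big)$, with $\omega\in\mathbb S^2$ and $|\tau|$ small. Consequently, an analytic function which vanishes to infinite order along $\Sigma$ at one point of such a neighborhood vanishes on the whole neighborhood.

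Apply this to the local equations of $V$. The set of points of $\Sigma$ near which $\Sigma\subset V$ then contains $z_0$ and is closed. It is also open in $\Sigma$, so it contains the connected component of $z_0$.
\end{proof}

\end{document}
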